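\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\bF}{\overline{F}}
\newcommand{\tr}{\mathsf{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\osc}{osc}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{Step #1.}}

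\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Entropy of the steady state of the asymmetric Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the synchronous dynamics of Ising spins coupled through a matrix with independent Gaussian entries. This Markov chain is not reversible, and its stationary law has no known closed form. We prove that the entropy per spin of this law converges at every positive temperature, and we identify the limit as the value of a least-action problem for a scalar sequence. The same principle applies to partial observations of the stationary chain. When a fraction of the spins is observed at all times, we obtain the entropy rate of the observed process and, outside a countable set of fractions, the Bayes-optimal error for the hidden spins. This proves a replica prediction of Bachschmid-Romano and Opper and supplies a rule for choosing among the solutions of their equations. We also show that this inference problem has a first-order transition at low temperature.
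\end{abstract}

\section{Introduction}

\subsection{Informal summary of the main results}

We consider $N$ spins that are updated simultaneously and interact through non-symmetric random couplings. Let $W$ be an $N\times N$ matrix with independent centered Gaussian entries of variance $1/N$, and fix $\beta>0$. Given $W$, the configuration evolves in $\Sigma_N:=\{-1,+1\}^N$ with transition probabilities
\begin{equation}\label{e.kernel}
P_W(x,y):=\prod_{i\le N}\pi\big(y_i\mid (Wx)_i\big),\qquad \pi(y\mid h):=\frac{e^{\beta yh}}{2\cosh\beta h}.
\end{equation}
This is the fully asymmetric Sherrington--Kirkpatrick model, also known as the random kinetic Ising model. It has a unique stationary law $\mu_W$, and we denote by $(X_t)_{t\in\mathbb Z}$ the stationary chain. For a symmetric matrix, $\mu_W$ would be an explicit Gibbs measure and its entropy could be read off a free energy. Here detailed balance fails, and no such description of $\mu_W$ is available \cite{DNB}.

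Our first result determines the limit of the entropy per spin of $\mu_W$. The limit is the least action of a sequence $(q_t)_{t\le0}$ in $[0,1]$, in which $q_t$ measures how much the present configuration reveals about an earlier one. Our second result concerns the situation in which only the spins $i\le\lambda N$ are observed. We compute the entropy rate of this hidden Markov process, and the smallest error with which a hidden spin can be inferred from $W$ and the entire observed trajectory. All of these statements concern the true stationary chain, so time is sent to infinity before $N$.

The model has long been studied through dynamical mean-field theory \cite{CS,MS}. For closely related models, this theory is rigorous over bounded time intervals when the initial condition is independent of the couplings \cite{BG,MoS}. Aguilera, Igarashi and Shimazaki \cite{AIS} used it to compute the entropy production and the entropy rate of the full chain. These quantities are averages of explicit functions of the spins and their local fields. The entropy of $\mu_W$ is not of this type, since it requires a sum over all possible pasts. We are not aware of an earlier formula for it, even a heuristic one.

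The inference of hidden spins in this model was studied in \cite{DR,BO,BHTR}. Bachschmid-Romano and Opper \cite{BO} predicted the Bayes-optimal error by the replica method. They assume replica symmetry, assume that the order parameters coupling different times vanish, and solve the resulting equations by iteration. The closest rigorous results are the replica formulas for generalized linear models with one layer \cite{BKMMZ}, two layers \cite{Gabrie} and any fixed number of layers \cite{CX}. There the layers have independent weights, the input is independent of the weights, and the depth is fixed. In our setting one matrix acts at all times, the law of $X_0$ depends on that matrix, and the past is infinite.

The proof has two parts. In the first, we show that stationary configurations at different times are nearly orthogonal, and we deduce that the stationary chain can be replaced by a chain started from the uniform law. This part uses Gaussian conditioning as in \cite{Bol} and the mean-field recursion of M\'ezard and Sakellariou \cite{MS}, which we justify simultaneously for all initial conditions. In the second, we solve the problem with a uniform start and a finite horizon. We use the adaptive interpolation of Barbier and Macris \cite{BM} with the order-preserving paths of Reeves \cite{Reeves}, and an overlap concentration argument in the spirit of \cite{Barbier,Reeves}. We represent the limit as a critical value of an explicit functional, a type of representation obtained in \cite{CM,DM}. As in the work of Dominguez and Mourrat \cite{DM}, derivatives are controlled through convexity in the directions that add information. The order parameters coupling different times are then removed by a deterministic argument adapted from the theory of spatially coupled recursions \cite{KRU,YJNP}.

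We treat only synchronous updates, independent Gaussian couplings and zero external field. We do not address whether an efficient algorithm attains the optimal error.

\subsection{Precise statement of the main results}

We write $H_W$ and $I_W$ for entropy and mutual information computed for a fixed matrix $W$. Their averages over $W$ are $H(\,\cdot\mid W)$ and $I(\,\cdot\,;\cdot\mid W)$. We denote by $\hh(m)$ the entropy of a $\pm1$ variable with mean $m$.

Our formulas are built from a scalar inference problem. Let $Z,Z'$ be independent standard Gaussian variables, and set
\[
M(h,v):=\E\tanh\beta(h+\sqrt v\,Z).
\]
For $q\in[0,1]$, let $x$ be a $\pm1$ variable with conditional mean $M(\sqrt q\,Z,1-q)$ given $(Z,Z')$, and put $\sigma(q):=H(x\mid Z)$. For $r\ge0$, let $y_r:=\sqrt r\,x+Z'$. For $\vartheta\in[0,1]$, let $y^\vartheta$ be the product of $x$ with an independent sign of mean $\vartheta$. A \emph{profile} is a step function $\theta:[0,1]\to[0,1]$. To each profile we associate
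\begin{equation}\label{e.L}
j_\theta(q,r):=\int_0^1 I\big(x;y^{\theta(s)},y_r\mid Z\big)\ud s,\qquad
L_\theta(q,q'):=\sup_{r\ge0}\Big\{j_\theta(q,r)-\frac r2(1-q')\Big\}.
\end{equation}
For $\lambda\in[0,1]$, we write $j_\lambda$ and $L_\lambda$ when $\theta$ is the indicator function of $(0,\lambda]$. Thus
\[
j_\lambda(q,r)=\lambda\sigma(q)+(1-\lambda)I(x;y_r\mid Z).
\]

\begin{theorem}\label{t.entropy}
For every $\beta>0$, we have the convergence in probability
\begin{equation}\label{e.entropy}
\lim_{N\to\infty}\frac1N H_W(X_0)=\inf\Big\{\sigma(q_0)+\sum_{t\le0}L_0(q_{t-1},q_t)\Big\},
\end{equation}
where the infimum is over finitely supported sequences $(q_t)_{t\le0}$ in $[0,1]$.
\end{theorem}

This is a special case of a formula for partial observations. Let $(\theta_t)_{t\in\mathbb Z}$ be profiles, all but finitely many of which vanish. We observe $Y=(Y_{t,i})$, where $Y_{t,i}$ is the product of $X_{t,i}$ with an independent sign of mean $\theta_{t,i}:=\theta_t(i/N)$. The value $1$ corresponds to an observed spin and the value $0$ to a hidden one. Times with $\theta_t=0$ may be omitted from $Y$.

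\begin{theorem}\label{t.general}
For every $\beta>0$, we have the convergence in probability
\begin{equation}\label{e.general}
\lim_{N\to\infty}\frac1N I_W(X;Y)=\cI:=\inf\sum_{t\in\mathbb Z}L_{\theta_t}(q_{t-1},q_t),
\end{equation}
where the infimum is over finitely supported sequences $(q_t)_{t\in\mathbb Z}$ in $[0,1]$.
\end{theorem}

We now suppose that the spins $i\le\lambda N$ are observed at all times. The entropy rate of the observed process is
\[
\mathfrak r_N(\lambda):=\lim_{T\to\infty}\frac1T H_W\big(X_{t,i}:1\le t\le T,\ i\le\lambda N\big).
\]

\begin{theorem}\label{t.rate}
For every $\beta>0$ and $\lambda\in[0,1]$, we have the convergence in probability
\begin{equation}\label{e.rate}
\lim_{N\to\infty}\frac{\mathfrak r_N(\lambda)}N=L^*(\lambda):=\min_{q\in[0,1]}\ \sup_{r\ge0}\Big\{j_\lambda(q,r)-\frac r2(1-q)\Big\}.
\end{equation}
\end{theorem}

Let $\cF$ be the $\sigma$-algebra generated by $W$ and $(X_{t,i}:t\in\mathbb Z,\ i\le\lambda N)$. The posterior magnetization of a hidden spin is $\mm_N:=\E[X_{0,N}\mid\cF]$.

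\begin{theorem}\label{t.bayes}
Fix $\beta>0$. For all but countably many $\lambda\in(0,1)$, the minimizer $q^*$ in \eqref{e.rate} is unique. For every $\lambda\in(0,1)$ at which it is unique, the corresponding supremum is attained at a unique $r^*$, and $\mm_N$ converges in law to
\[
\mm^*:=\E[x\mid Z,y_{r^*}],\qquad\text{computed at } q=q^*.
\]
In particular, the smallest probability of error in guessing $X_{0,N}$ from $\cF$ converges to $\frac12(1-\E|\mm^*|)$.
\end{theorem}

The critical point equations of \eqref{e.rate} are the stationary form of \cite[(30)--(31)]{BO}, where the coupling strength is our $\beta$ and the overlap of the hidden spins is $(q-\lambda)/(1-\lambda)$. Theorem~\ref{t.bayes} confirms the predictions \cite[(34)--(35)]{BO}, provided that one takes the solution that minimizes \eqref{e.rate}. The next result shows that these equations can have several solutions, and that the selected one jumps.

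\begin{proposition}\label{p.jump}
If $\beta$ is so large that $\E\hh(\tanh\beta Z)<1/144$, then $q=1/2$ is never a minimizer in \eqref{e.rate}, and for some $\lambda\in(0,1)$ there are minimizers on both sides of $1/2$.
\end{proposition}

\subsection{Organization of the paper}

Section~\ref{s.prelim} collects standard tools. Section~\ref{s.decor} shows that stationary configurations at different times are nearly orthogonal, and Section~\ref{s.compare} uses this to compare the stationary chain with a uniformly started one. Section~\ref{s.enriched} introduces an enriched free energy for the latter chain and establishes the equation that it approximately solves. Section~\ref{s.critical} derives the finite-horizon formula. The main results are proved in Section~\ref{s.proofs}.

\section{Preliminaries}\label{s.prelim}

We write $a\cdot b$ and $|a|$ for the Euclidean scalar product and norm of vectors or matrices, $\|a\|$ for the operator norm, and $\E_W$ for the expectation given $W$. Unless stated otherwise, constants $C$ may depend on $\beta$, on the time horizon and on the profiles, but not on $N$. The moments of $\|W\|$ are bounded, and $\P\{\|W\|\le3\}\to1$. We set $\kappa:=\E\tanh^2\beta Z<1$. The function $M$ is Lipschitz in both variables and odd in the first.

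Besides the theorems of Sanov and Hoeffding and the I-MMSE identity, we use the following facts. Here $\gamma$ is the standard Gaussian measure on a Euclidean space.
\begin{itemize}
\item[(G1)] If $\gamma(\mathcal A)\ge1/2$, then the points at distance more than $\rho$ from $\mathcal A$ have measure at most $e^{-\rho^2/2}$. A $1$-Lipschitz function has variance at most $1$ under $\gamma$.
\item[(G2)] If the law of $\omega$ has relative entropy $D$ with respect to $\gamma$, then $\omega$ can be coupled with $\omega'\sim\gamma$ so that $\E|\omega-\omega'|^2\le2D$ \cite{Tal}.
\item[(G3)] If $Z_1,Z_2$ are standard Gaussian variables with correlation $\rho$, then $|\mathrm{Cov}(F(Z_1),F(Z_2))|\le|\rho|\Var F(Z_1)$. Equivalently, $\Var\E[F(\sqrt wZ+\sqrt{1-w}Z')\mid Z]\le w\Var F(Z)$ for $w\in[0,1]$. Both follow from the Hermite expansion.
\item[(F)] If two random vectors in $\{\pm1\}^d$ can be coupled so as to differ in at most $\delta d$ coordinates on average, with $\delta\le1/2$, then their entropies differ by at most $d\,\hh(1-2\delta)$. This is Fano's inequality.
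\end{itemize}

We realize the dynamics as $X_{t+1}=f(WX_t,\xi_{t+1})$, where the $\xi_t$ are independent standard Gaussian vectors and $f$ acts coordinatewise by
\[
f(h,\xi):=\sign\big(\tanh\beta h+2\P\{Z\le\xi\}-1\big).
\]
If two chains $X,X'$ with fixed matrices $W,W'$ use the same vectors $\xi_t$, then $d_t:=\E|X_t-X_t'|^2/N$ satisfies
\begin{equation}\label{e.sync}
d_{t+1}\le2\beta\Big(\|W\|\sqrt{d_t}+\big(\E|(W-W')X_t'|^2/N\big)^{1/2}\Big).
\end{equation}
Indeed, two updated spins differ with probability equal to half the difference of their means.

Finally, we describe the \emph{Gaussian representation} of $W$ along a sequence $v_0,v_1,\ldots$ of vectors. Let $e_0,e_1,\ldots$ be obtained from it by the Gram--Schmidt procedure, and put $g_t:=\sqrt N\,We_t$. When $v_t$ lies in the span of its predecessors, we set $e_t:=0$ and let $g_t$ be an independent standard Gaussian vector. For a finite sequence, let $E$ and $G$ be the matrices with columns $e_t$ and $g_t/\sqrt N$. With $W''$ an independent copy of $W$, set $\tW:=W(\Id-EE^\tr)+W''EE^\tr$, so that
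\begin{equation}\label{e.rep}
W=\tW(\Id-EE^\tr)+GE^\tr.
\end{equation}
Suppose that each $v_t$ is a function of $g_0,\ldots,g_{t-1}$ and of some randomness independent of $W$. By rotational invariance, the $g_t$ and $\sqrt N\,\tW$ are then independent standard Gaussian arrays, independent of that randomness. This applies to the trajectory of a chain whose initial condition is independent of $W$.

\section{Decorrelation in the steady state}\label{s.decor}

In this section we rule out any frozen component in the stationary chain.

\begin{proposition}\label{p.decor}
For every $t\ge1$, the overlap $X_0\cdot X_t/N$ of the stationary chain tends to zero in probability.
\end{proposition}

Since $X_0$ depends on $W$, we need a description of the dynamics that holds for all initial conditions at once. The \emph{orbit} of $m\in[-1,1]^N$ is defined coordinatewise by
\[
m_0:=m,\qquad m_{t+1}:=M\big(Wm_t,\,1-|m_t|^2/N\big).
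\]
The \emph{chain started from $m$} is the chain whose initial spins are independent with means $m_i$. For this chain and a horizon $K$, let $D(W,m)$ be the largest of the numbers
\[
\frac1N\big\|\E_W(X_t-m_t)(X_t-m_t)^\tr\big\|,\qquad \frac1N\E_W\big|(X_s-m_s)\cdot(X_t-m_t)\big|,\qquad s,t\le K,\ s\ne t.
\]

\begin{proposition}\label{p.uniform}
For every $K$, the quantity $\sup_{m}D(W,m)$ tends to zero in probability. In particular, $X_s\cdot X_t=m_s\cdot m_t+o(N)$ for $s\ne t$, uniformly in $m$.
\end{proposition}

After proving this, we show that orbits cannot return many times near a point of macroscopic norm, and that they are precompact in the limit of large $N$. Together, these two facts force orbits to tend to zero.

\subsection{The mean-field recursion from arbitrary initial conditions}

\begin{lemma}\label{l.fresh}
Fix $n$ and $K$. Let $\cV$ be a subspace of dimension at most $K+1$, and condition on the restriction of $W$ to $\cV$. Assume that this restriction has norm at most $3$ and that the orbit $m_0,\ldots,m_K$ lies in $\cV$. Let $X^1,\ldots,X^n$ be chains started from $m_0$ that are independent given $W$, and order the vectors $(X^j_t)_{j\le n,\,t\le K}$ lexicographically in $(j,t)$. Then the projection of $X_t^j-m_t$ onto the span of $\cV$ and of the preceding vectors has a norm that is bounded in every $L^p$, uniformly in $N$ and in the conditioning.
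\end{lemma}

\begin{proof}
A vector with independent, centered and bounded coordinates has a projection with bounded moments on any fixed subspace of bounded dimension. This settles the case $t=0$. For the induction step, drop the index $j$ and write $X_t-m_t=y+z$, where $y$ is the projection in the statement. Since
\[
|z|^2=N-|m_t|^2-2m_t\cdot y-|y|^2,
\]
the number $|z|^2/N$ is within $C|y|/\sqrt N$ of $1-|m_t|^2/N$. Condition on $X_t$, on the preceding vectors, and on the restriction of $W$ to the span of $\cV$ and the preceding vectors. Then $Wz$ has independent centered Gaussian coordinates of variance $|z|^2/N$. Hence $X_{t+1}$ has independent coordinates, with mean vector $M(Wm_t+Wy,|z|^2/N)$. This vector is within $C(1+\|W\|)|y|$ of $m_{t+1}$. H\"older's inequality and the first sentence of the proof complete the induction.
\end{proof}

With $m_0=0$ and $\cV=\{0\}$, the lemma says that all overlaps between distinct configurations of uniformly started chains are $O(N^{-1/2})$ in every $L^p$. This remains true, with the same proof, if the field $WX_t$ is replaced by $\sqrt\tau\,WX_t$ plus a fresh vector of independent centered Gaussian variables, because $M(0,v)=0$.

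\begin{proof}[Proof of Proposition~\ref{p.uniform}]
For two systems whose chains are coupled, the values of $D$ differ by at most
\begin{equation}\label{e.Dcont}
C\max_{t\le K}\big(\E|X_t-X_t'|^2+|m_t-m_t'|^2\big)^{1/2}/\sqrt N.
\end{equation}
By \eqref{e.sync}, on the event $\|W\|\le3$, the map $D(W,\cdot)$ therefore has a modulus of continuity in $|m-m'|/\sqrt N$ that does not depend on $N$. The cube has a $\delta\sqrt N$-net with at most $(1+2/\delta)^N$ points. It thus suffices to show that, for all $\eta,b>0$ and $N$ large, every fixed $m$ satisfies
\begin{equation}\label{e.superexp}
\P\{\|W\|\le3,\ D(W,m)>\eta\}\le e^{-bN}.
\end{equation}

Condition on $Wm_0,\ldots,Wm_K$, and let $\cV$ be the span of $m_0,\ldots,m_K$. The matrix $W$ remains Gaussian on $\cV^\perp$, and we may assume that its restriction to $\cV$ has norm at most $3$. For two independent chains we have
\[
\big\|\E_W(X_t-m_t)(X_t-m_t)^\tr\big\|^2\le\E_W\big((X_t^1-m_t)\cdot(X_t^2-m_t)\big)^2.
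\]
Lemma~\ref{l.fresh} then shows that the conditional mean of $D(W,m)$ is $O(N^{-1/2})$. By Markov's inequality and (G1), outside an event of conditional probability $e^{-bN}$, there is a matrix $W'$ that agrees with $W$ on $\cV$ and satisfies
\[
|W-W'|\le\sqrt{2b},\qquad D(W',m)=O(N^{-1/2}).
\]
The two matrices have the same orbit up to time $K$. The chain $X'$ driven by $W'$ satisfies
\[
\E_{W'}|(W-W')X_t'|^2=\E_{W'}|(W-W')(X_t'-m_t)|^2\le2bN\,D(W',m)=o(N).
\]
If $\|W\|\le3$, then \eqref{e.sync} and \eqref{e.Dcont} give $D(W,m)=o(1)$. This proves \eqref{e.superexp}.
\end{proof}

\subsection{Absence of recurrent orbits}

\begin{lemma}\label{l.return}
For every $q>0$ there are $\delta>0$ and an integer $R$ with the following property. For any fixed times $0<t_1<\cdots<t_R$, the probability that there exists $m\in[-1,1]^N$ with
\begin{equation}\label{e.return}
|m|^2\ge qN\quad\text{and}\quad \max_{j\le R}|m_{t_j}-m|\le\delta\sqrt N
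\end{equation}
tends to zero.
\end{lemma}

\begin{proof}
Set $b:=(1-\kappa)q/4$, and choose $\zeta\in(0,1)$ with $\log(1/\zeta)\le b^2/8$. Choose $R\ge2$ and $\delta<q/4$ so that $\kappa^{R-1}\le q/4$ and $\delta':=\delta+3/\sqrt R\le(1-\zeta)b^2/8$. For a trajectory up to time $K:=t_R$, put
\[
\Gamma_{st}:=X_s\cdot X_t/N,\qquad \bar x:=R^{-1}\sum_{j\le R}X_{t_j}.
\]
Call $\Gamma$ \emph{bad} if $|\Gamma_{s+1,t+1}|>\kappa|\Gamma_{st}|+b$ for some $s<t<K$. If $\Gamma$ is not bad, then $|\Gamma_{t_{R-1},t_R}|\le\kappa^{R-1}+b/(1-\kappa)\le q/2$. We estimate in two ways the quantity
\[
J:=\E\Big[\one_{\{\Gamma\text{ bad}\}}\prod_{i\le N}(1+\zeta\bar x_iX_{0,i})\Big]
\]
for the uniformly started chain.

\step{1: upper bound}
In the Gaussian representation along the trajectory, $WX_t=\sum_{j\le t}c_{tj}g_j$, where the coefficients $c_{tj}$ are determined by $\Gamma$. For each possible value $\Gamma^0$ of $\Gamma$, use the corresponding coefficients to define
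\[
X^0_{t+1}:=f\Big(\sum_{j\le t}c_{tj}g_j,\ \xi_{t+1}\Big).
\]
These vectors are independent of $X_0$, are i.i.d.\ across sites, and coincide with $X_{t+1}$ on the event $\Gamma=\Gamma^0$. By (G3), we have $|\E X^0_{s+1,i}X^0_{t+1,i}|\le\kappa|\Gamma^0_{st}|$ for $s<t$. The event $\Gamma=\Gamma^0$ is contained in the event that $(X^0_t)_{1\le t\le K}$ has the overlaps prescribed by $\Gamma^0$. The latter does not involve $X_0$, and for bad $\Gamma^0$ it has probability at most $2e^{-b^2N/2}$ by Hoeffding's inequality. With $\bar x$ computed from $X^0$, the product in $J$ averages to $1$ over $X_0$. Summing over $\Gamma^0$ gives
\[
J\le2(N+1)^{(K+1)^2}e^{-b^2N/2}.
\]

\step{2: lower bound}
Fix a matrix $W$ for which $\sup_mD(W,m)$ is sufficiently small and some $m$ satisfies \eqref{e.return}. For the chain started from $m$, with probability at least $1/2$, we have $|\bar x-m|\le\delta'\sqrt N$ and $\Gamma_{t_{R-1},t_R}>q/2$, so that $\Gamma$ is bad. The law of this chain has density $\prod_i(1+m_iX_{0,i})$ with respect to that of the uniformly started chain. On the event just described,
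\[
\prod_i(1+m_iX_{0,i})\le\zeta^{-N}\prod_i(1+\zeta m_iX_{0,i})\le e^{b^2N/4}\prod_i(1+\zeta\bar x_iX_{0,i}).
\]
By Proposition~\ref{p.uniform}, the probability in the statement is therefore at most $2e^{b^2N/4}J+o(1)$. This tends to zero by Step 1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.decor}]
Let $(m_t)$ be the orbit of the stationary configuration $X_0$.

\step{1: passage to the limit}
Take the Gaussian representation along $(m_t)$, and write $m_t=\sqrt N\sum_{j\le t}c_{tj}e_j$. The vector $c_t:=(c_{tj})_j$ lies in the unit ball of $\ell^2$. Let $\nu_N$ be the empirical law of the sequences $(g_{j,i})_{j\ge0}$ over $i\le N$, and let $\gamma$ be the law of an i.i.d.\ standard Gaussian sequence. If $X_0$ were uniform and independent of $W$, these sequences would be independent with law $\gamma$. The actual law of $(W,X_0)$ has density at most $2^N$ with respect to that one.

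Since $\log2<1$, Sanov's theorem shows that each finite-dimensional marginal of $\nu_N$ approaches, in probability, the compact set of laws of relative entropy at most $1$. Along a subsequence, which may be extracted from any given one, $((c_t),\nu_N)$ thus converges in law to a limit $((c_t),\nu)$ in which $\nu$ has relative entropy at most $1$ with respect to $\gamma$. In particular $\nu\ll\gamma$. The definition of the orbit gives
\begin{equation}\label{e.isometry}
c_{s+1}\cdot c_{t+1}=\int\Psi(c_s)\Psi(c_t)\ud\nu,\qquad\text{where}\quad\Psi(c)(g):=M(c\cdot g,1-|c|^2).
\end{equation}

\step{2: the limit orbit is precompact in $\ell^2$}
Fix a realization of the limit. Consider times $t_n\to\infty$ such that $c_{t_n}$ converges weakly to some $c$ and $|c_{t_n}|^2\to|c|^2+v$. Define the \emph{defect} of this sequence as $w:=v/(1-|c|^2)\in[0,1]$, with $w:=0$ if $|c|=1$.

Under $\gamma$, the Gaussian variable $(c_{t_n}-c)\cdot g$ has variance tending to $v$, and its covariance with each fixed linear functional tends to zero. It is therefore asymptotically distributed as $\sqrt vZ$ and independent of $g$, and this persists under $\nu\ll\gamma$. It follows that $\Psi(c_{t_n})$ converges weakly to $\Psi(c)$ in $L^2(\nu)$, and that its squared norm converges to $\int\Psi(c)^2\ud\nu+v^+$, where
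\[
v^+:=\int\Var_Z M\big(c\cdot g+\sqrt vZ,\,1-|c|^2-v\big)\ud\nu.
\]
By \eqref{e.isometry}, the assignment $c_{t+1}\mapsto\Psi(c_t)$ extends to a linear isometry between closed spans. Hence $c_{t_n+1}$ converges weakly to some $c^+$ with $|c^+|^2=\int\Psi(c)^2\ud\nu$, and $|c_{t_n+1}|^2\to|c^+|^2+v^+$. Set
\[
\eta:=\inf_{|c|\le1}\int\E\Big[1-\tanh^2\beta\big(c\cdot g+\sqrt{1-|c|^2}\,Z\big)\Big]\ud\nu.
\]
We have $\eta>0$, because the argument of $\tanh\beta(\cdot)$ is standard Gaussian under $\gamma$ for every $c$, and $\nu\ll\gamma$. By (G3),
\[
v^+\le w\int\Var_Z\tanh\beta\big(c\cdot g+\sqrt{1-|c|^2}\,Z\big)\ud\nu\le w(1-\eta-|c^+|^2)\le(1-\eta)w\,(1-|c^+|^2).
\]
The defect of $(t_n+1)$ is thus at most $(1-\eta)w$. Any sequence of times has a subsequence whose predecessors have a defect. The supremum of all defects is therefore at most $1-\eta$ times itself, so it vanishes. Every weakly convergent subsequence of $(c_t)$ then converges strongly.

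\step{3: conclusion}
Suppose that, with positive probability, $c_t$ does not tend to zero. By Step 2 it then has a non-zero strong cluster point. By countability, there are a rational $q>0$ and deterministic times $t_0<\cdots<t_R$ such that, with positive probability,
\[
|c_{t_0}|^2>q\quad\text{and}\quad\max_{j\le R}|c_{t_j}-c_{t_0}|<\delta,
\]
where $\delta$ and $R$ are given by Lemma~\ref{l.return}. These are open conditions, so their probability stays bounded away from zero at finite $N$. This contradicts Lemma~\ref{l.return} with $m=m_{t_0}$. Hence $\E|c_s|\to0$ as $s\to\infty$. By stationarity and Proposition~\ref{p.uniform},
\[
\E|X_0\cdot X_t|/N=\E|X_s\cdot X_{s+t}|/N\le\E|m_s|/\sqrt N+o(1).
\]
We let $N\to\infty$ along the subsequence and then $s\to\infty$.
\end{proof}

\section{Comparison with the uniform start}\label{s.compare}

In this section we transfer entropy estimates from the uniformly started chain $X^\circ$ to the stationary chain $X$. Fix $T\ge1$ and profiles $\theta_1,\ldots,\theta_T$, and let $Y^\circ$ and $Y$ be the observations of the two chains at times $1,\ldots,T$.

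\begin{proposition}\label{p.compare}
Let $\cE_N$ be events that depend only on $W$ and have probability bounded away from zero. Then
\begin{align}
\E[H_W(Y\mid X_0)\mid\cE_N]&=H(Y^\circ\mid W,X_0^\circ)+o(N),\label{e.forward}\\
\E[H_W(X_T)\mid\cE_N]&\le H(X_T^\circ\mid W)+o(N).\label{e.backward}
\end{align}
\end{proposition}

\begin{proof}
We condition the stationary chain on $\cE_N$ throughout. Its relative entropy with respect to the uniformly started chain is then at most $N$, whatever the length of the trajectory. The idea is to share this cost among many time windows. Fix $n$, set $\ell:=n(T+1)$, and split $\{0,\ldots,\ell-1\}$ into $n$ blocks of $T+1$ consecutive times. We call the last time of a block a \emph{junction}. In this proof, constants do not depend on $n$, and $o(1)$ refers to $N\to\infty$ with $n$ fixed.

\step{1: the coupling}
Let $\xi_0$ be the coordinatewise product of $X_0$ with the absolute value of an independent standard Gaussian vector, so that $X_0=f(0,\xi_0)$. Take the Gaussian representation along $X_0,\ldots,X_{\ell-1}$, and set
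\[
\omega:=\big((\xi_t,g_t)_{t<\ell},\ \sqrt N\,\tW\big).
\]
For a uniform start, $\omega$ would be standard Gaussian. Its relative entropy is therefore at most $N$.

We define a second system $(W',X')$, where $W'$ has the unconditioned law of $W$. Set $X_0':=f(0,\xi_0')$. If $t$ is not a junction, set $X_{t+1}':=f(W'X_t',\xi_{t+1}')$. If $t$ is a junction, set $X_{t+1}':=f(g_t',\xi_{t+1}')$, where $g_t'$ is a fresh standard Gaussian vector. Given $W'$, the blocks of $X'$ are independent uniformly started chains. Define $\omega'$, $E'$ and $G'$ from the Gaussian representation along $X'$, except that at a junction we use the fresh vector $g_t'$ in place of $\sqrt N\,W'e_t'$. Then $\omega'$ is standard Gaussian. By (G2), the two systems can be coupled so that $\E|\omega-\omega'|^2\le2N$.

By Proposition~\ref{p.decor} and Lemma~\ref{l.fresh}, in each system $|e_t-X_t/\sqrt N|\to0$ in probability. The field that produces $X_{t+1}$ is therefore within $o(\sqrt N)$ of $g_t$ in $L^2$, and likewise for $X'$. In the second system, the argument of the sign in $f$ has density at most $1/2$. For any $\rho>0$, two corresponding spins can differ only if this argument is at most $\rho$ in absolute value, or if the two arguments differ by at least $\rho$. Taking $\rho=\ell^{-1/3}$ gives
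\begin{equation}\label{e.close}
\frac1N\sum_{t<\ell}\E|X_t-X_t'|^2\le C(\ell\rho+\rho^{-2})+o(1)\le C\ell^{2/3}+o(1).
\end{equation}

\step{2: the difference of the matrices}
Set $W^*:=\tW'(\Id-E'E'^\tr)+G'E'^\tr$. By \eqref{e.rep},
\[
W-W^*=(\tW-\tW')(\Id-EE^\tr)+\tW'(E'E'^\tr-EE^\tr)+(G-G')E^\tr+G'(E-E')^\tr.
\]
The event $\Omega:=\{\|\tW'\|\le3,\ \|G'\|\le3\}$ has probability tending to one, and \eqref{e.close} yields
\[
\E\big[|W-W^*|^2\one_\Omega\big]\le C\ell^{2/3}+o(1).
\]
The matrix $W^*-W'$ has an operator norm that is bounded in probability, and it vanishes on the vectors orthogonal to all $e_t'$ with $t$ a junction.

Call random vectors $z^1,\ldots,z^n\in\Sigma_N$ \emph{admissible} if their overlaps with each other, and with $X_t'$ at every junction $t$, tend to zero in probability. For such vectors,
\[
\sum_j|(W-W^*)z^j|^2\le(1+o(1))N|W-W^*|^2\quad\text{and}\quad|(W^*-W')z^j|^2=o(N)
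\]
in probability. Since $\|W-W'\|$ has bounded moments, we obtain
\begin{equation}\label{e.test}
\frac1{nN}\sum_{j\le n}\E|(W-W')z^j|^2\le Cn^{-1/3}+o(1).
\end{equation}

\step{3: proof of \eqref{e.forward}}
For each block $j$, draw fresh noise. Use it to run one chain $(z^j_s)_{s\le T}$ with matrix $W'$ from the first configuration of $X'$ in that block, and one chain with matrix $W$ from the first configuration of $X$ in that block.

For each $s<T$, the vectors $(z^j_s)_j$ are admissible. For overlaps between different blocks this follows from Lemma~\ref{l.fresh}. Within a block, index the times by $0,\ldots,T$, and let $(m_t)$ be the orbit of the first configuration of $X'$ under $W'$. By Proposition~\ref{p.uniform}, both $z^j_s\cdot X_T'$ and $X_s'\cdot X_T'$ equal $m_s\cdot m_T+o(N)$. The second of these is $o(N)$ by Lemma~\ref{l.fresh}.

By \eqref{e.sync}, \eqref{e.close} and \eqref{e.test}, the fraction of spins at which the two chains differ, averaged over $j$, tends to zero as $N\to\infty$ and then $n\to\infty$. The same holds for their observations if we use the same random signs. We apply (F) conditionally on the coupled systems. By stationarity, the two averaged entropies are those in \eqref{e.forward}.

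\step{4: proof of \eqref{e.backward}}
Let $\rho_W$ be the law of $X_T^\circ$ given $W$. For every $t$, we have $H_W(X_T)\le-\E_W\log\rho_W(X_t)$. Let $t$ be the junction of block $j$. Sample $(z^j_s)_{s\le T}$, using fresh randomness, from the law of the uniformly started chain with matrix $W'$ conditioned to end at $X_t'$. Given $W'$, the $z^j$ are again independent uniformly started chains, and they end at the junction configurations. By Lemma~\ref{l.fresh}, the vectors $(z^j_s)_j$ are admissible for each $s<T$.

The form of \eqref{e.kernel} gives
\[
|\log\rho_W(X_t)-\log\rho_W(X_t')|\le\beta\|W\|\sqrt N\,|X_t-X_t'|.
\]
By Jensen's inequality,
\[
\E\log\frac{\rho_W(X_t')}{\rho_{W'}(X_t')}\ge\sum_{s<T}\E\log\frac{P_W(z^j_s,z^j_{s+1})}{P_{W'}(z^j_s,z^j_{s+1})}\ge-2\beta\sqrt N\sum_{s<T}\E|(W-W')z^j_s|.
\]
Finally, $-\E\log\rho_{W'}(X_t')=H(X_T^\circ\mid W)$. We average over $j$, use \eqref{e.close} and \eqref{e.test}, and let $N\to\infty$ and then $n\to\infty$.
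\end{proof}

\section{The enriched free energy}\label{s.enriched}

In this section and the next, the chain starts from the uniform law at time $0$, and we drop the superscript $\circ$. The horizon $T\ge1$ and the profiles $\theta_0,\ldots,\theta_T$ are fixed. We embed the problem in a family that interpolates with a system of independent sites.

The parameters are $\tau\in[0,1]$ and a pair $p=(a,r)$ of symmetric $T\times T$ matrices with $0\preceq a\preceq(1-\tau)\Id$ and $r\succeq0$. Pairs are ordered componentwise. The symmetric bilinear form
\[
B(p,p'):=\tfrac12(a\cdot r'+r\cdot a')
\]
is non-degenerate, and it is non-negative when $p,p'\succeq0$. For an array indexed by times and sites, we write $X_{\bullet i}:=(X_{t,i})_{0\le t<T}$.

In the enriched model, $X_{t+1}=f(h_t,\xi_{t+1})$ with
\[
h_t:=\sqrt\tau\,WX_t+V_t+U_t.
\]
The vectors $V_{\bullet i}$ and $U_{\bullet i}$ are independent, centered and Gaussian, with covariances $a$ and $(1-\tau)\Id-a$. The data consist of $W$, $V$, $Y$ and the vectors $\sqrt r\,X_{\bullet i}+Z_i$, where the $Z_i$ are independent standard Gaussian vectors. We write $\langle\cdot\rangle$ for the conditional expectation given the data. With $b_i:=rX_{\bullet i}+\sqrt r\,Z_i$, the partition function is
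\begin{multline*}
\cZ:=2^{-N}\sum_{x_0,\ldots,x_T}\ \prod_{i\le N}\E_U\Big[\prod_{t<T}\pi\big(x_{t+1,i}\mid\sqrt\tau(Wx_t)_i+V_{t,i}+U_{t,i}\big)\Big]\\
\times\prod_{t\le T}(1+\theta_{t,i}x_{t,i}Y_{t,i})\,\exp\Big(b_i\cdot x_{\bullet i}-\tfrac12x_{\bullet i}\cdot rx_{\bullet i}\Big).
\end{multline*}
This is the density of the observations given $(W,V)$, with respect to a product of uniform and standard Gaussian measures. We set
\[
F_N:=\frac1N\log\cZ,\qquad\bF_N(\tau,p):=\E F_N-\frac1N\sum_{t,i}\big(\log2-\hh(\theta_{t,i})\big).
\]
The original problem corresponds to $\bF_N(1,0)=-I(X;Y\mid W)/N$.

Let $u_t:=\beta(X_{t+1}-\tanh\beta h_t)$, and define $S_N(\tau,p):=(Q,\hQ)$ by
\[
Q:=\frac1N\sum_i\E\langle X_{\bullet i}\rangle\langle X_{\bullet i}\rangle^\tr,\qquad
\hQ:=\frac1N\sum_i\E\langle u_{\bullet i}\rangle\langle u_{\bullet i}\rangle^\tr.
\]
The two main results of the section are as follows. All estimates are uniform when $r$ stays bounded.

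\begin{proposition}\label{p.deriv}
The derivative of $\bF_N(\tau,\cdot)$ in a direction $k$ is $B(S_N,k)$. The map $S_N(\tau,\cdot)$ is non-decreasing, and $0\preceq S_N\preceq((1+o(1))\Id,\beta^2\Id)$. The derivative $\partial_\tau\bF_N$ is bounded.
\end{proposition}

\begin{proposition}\label{p.HJ}
Let $e_N:=\partial_\tau\bF_N-\frac12B(S_N,S_N)$, and fix $\eps>0$. Consider families $(p(s))_{\eps\le s\le2\eps}$ of parameters with $p(s')-p(s)\succeq(0,(s'-s)\Id)$ for $s\le s'$. Uniformly over $\tau$ and over such families,
\[
\lim_{N\to\infty}\int_\eps^{2\eps}|e_N(\tau,p(s))|\ud s=0.
\]
\end{proposition}

\subsection{Derivatives of the free energy}

\begin{proof}[Proof of Proposition~\ref{p.deriv}]
The identity $\nabla_r\bF_N=Q/2$ is the I-MMSE identity. For the other derivatives, write $N\E F_N=\E\int\cZ\log\cZ$, where the integral is over the observations and the expectation is over $(W,V)$. For any second-order operator $\Delta=A\cdot\nabla^2$ with constant coefficients,
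\[
\Delta(\cZ\log\cZ)=(1+\log\cZ)\Delta\cZ+\nabla\cZ\cdot A\nabla\cZ/\cZ.
\]
A change in $a$ moves covariance from $U$ to $V$. By the heat equation, the terms containing $1+\log\cZ$ cancel. Since $\nabla_V\log\cZ=\langle u\rangle$, we get $\nabla_a\bF_N=\hQ/2$.

An increase in $\tau$ moves variance from $U$ to the entries of $\sqrt\tau\,W$. The gradient of $\log\cZ$ with respect to that matrix is $\langle\sum_tu_tX_t^\tr\rangle$. The difference between $1/N$ times the Laplacian of $\cZ$ in that matrix and its Laplacian in $V$ is $\cZ\langle\Lambda\rangle$, where
\[
\Lambda:=\sum_{s\ne t}\frac{X_s\cdot X_t}N\,u_s\cdot u_t
\]
and $s,t$ range over $\{0,\ldots,T-1\}$. The terms with $s=t$ cancel because $|X_t|^2=N$. Let $(X,u)$ and $(X',u')$ be independent samples under $\langle\cdot\rangle$, and put $R^x_{st}:=X_s\cdot X_t'/N$ and $R^u_{st}:=u_s\cdot u_t'/N$. We obtain
\begin{equation}\label{e.dtau}
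\partial_\tau\bF_N=\tfrac12\E\langle R^x\cdot R^u\rangle+\tfrac12\E[\Lambda(F_N+N^{-1})].
\end{equation}
Given the past and $h_t$, the coordinates of $u_t$ are independent and centered, with variance at most $\beta^2$. Together with the remark after Lemma~\ref{l.fresh}, this gives
\begin{equation}\label{e.Lambda}
\E\Lambda=0,\qquad\E\Lambda^2\le C,
\end{equation}
as well as the bounds on $S_N$. We also have $|F_N|\le C(1+\|W\|+(|V|+|b|)/\sqrt N)$, so \eqref{e.dtau} is bounded.

For fixed $\tau$, the joint law of $(W,X,V+U,u)$ does not depend on $p$. Increasing $a$ or $r$ amounts to revealing further Gaussian observations of $V+U$ or of $X$. Second moment matrices of conditional expectations increase with the conditioning, so $S_N$ is non-decreasing.
\end{proof}

\subsection{Concentration of the free energy and of the overlap}

\begin{lemma}\label{l.conc}
We have $\Var F_N\to0$, uniformly in the parameters.
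\end{lemma}

\begin{proof}
The logarithm of the factor $\E_U[\cdots]$ in $\cZ$ is Lipschitz in the fields at site $i$, and it is bounded by $C$ times one plus their norm. Viewing $F_N$ as a function of $(W,Y,V,b)$, we deduce that
\begin{equation}\label{e.Lip}
|F_N-F_N'|\le C\|W-W'\|+CK\big(|Y-Y'|+|V-V'|+|b-b'|\big)/\sqrt N,
\end{equation}
where $K:=1+\|W\|+\|W'\|+(|V|+|V'|+|b|+|b'|)/\sqrt N$. To handle a change in $Y$, we flip the summation variables $x_{t,i}$ at the coordinates where $Y$ and $Y'$ differ, and use the Cauchy--Schwarz inequality.

Take the Gaussian representation along $X_0,\ldots,X_{T-1}$. Define $\widehat X_0:=X_0$ and
\[
\widehat X_{t+1}:=f(\sqrt\tau\,g_t+V_t+U_t,\xi_{t+1}),\qquad
\widehat W:=\tW+\frac1N\sum_{t<T}(g_t-\tW\widehat X_t)\widehat X_t^\tr.
\]
Define $\widehat Y$ and $\widehat b$ from $\widehat X$ with the same noise as $Y$ and $b$. By Lemma~\ref{l.fresh}, $|WX_t-g_t|=o(\sqrt N)$ in probability. It follows that $|X_t-\widehat X_t|=o(\sqrt N)$ and $\|W-\widehat W\|=o(1)$. By \eqref{e.Lip}, we may replace $F_N$ by its value $\widehat F$ at $(\widehat W,\widehat Y,V,\widehat b)$.

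The site variables $(g,\widehat X,V,\widehat Y,\widehat b)_i$ are independent of $\tW$ and of each other, and have bounded moments. They are identically distributed within each of the finitely many classes of sites on which all profiles are constant. Given these variables, $\widehat F$ is a $C$-Lipschitz function of $\tW$, so its conditional variance is $O(1/N)$ by (G1). Its conditional mean is invariant under permutations of the sites that preserve the classes.

By the law of large numbers in the quadratic Wasserstein distance, two independent samples of the site variables can be matched by such a permutation up to a Euclidean error $o(\sqrt N)$. By \eqref{e.Lip}, the two conditional means differ by $o(1)$. Thus $F_N$ concentrates in probability, and hence in $L^2$ because its moments are bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.HJ}]
Fix $\delta\in(0,\eps)$, and set $\osc(p):=\Tr Q(a,r+\delta\,\Id)-\Tr Q(a,r)$. We show that
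\begin{equation}\label{e.overlap}
\E\langle|R^x-Q|\rangle\le C\sqrt{\osc(p)}+o(1).
\end{equation}
This is enough. Indeed, $R^u$ is bounded and has mean $\hQ$, so \eqref{e.dtau}, \eqref{e.Lambda} and Lemma~\ref{l.conc} give $|e_N|\le C\sqrt{\osc}+o(1)$. For $s\le2\eps-\delta$, we have $\osc(p(s))\le\Tr Q(p(s+\delta))-\Tr Q(p(s))$. Therefore $\int\osc(p(s))\ud s\le C\delta$, and $\delta$ is arbitrary.

\step{1: fluctuations given the data}
Let $\Sigma_t$ be the conditional covariance matrix of $X_t$. Raising $r$ by $\delta\,\Id$ amounts to observing, for each $t<T$, the vector $\sqrt\delta X_t$ in fresh standard Gaussian noise. Linear regression shows that this reduces the conditional variance of $X_t$ along a top eigenvector of $\Sigma_t$ by at least $\|\Sigma_t\|-1/\delta$ on average. The total expected reduction of variance is $N\osc(p)$. Hence $\E\|\Sigma_t\|\le1/\delta+N\osc(p)$. Expanding the variance of $X_s\cdot X_t'$ gives
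\[
\langle(R^x_{st}-\langle R^x_{st}\rangle)^2\rangle\le\frac3N\max(\|\Sigma_s\|,\|\Sigma_t\|),
\]
so that $\E\langle|R^x-\langle R^x\rangle|^2\rangle\le C\osc(p)+o(1)$.

\step{2: fluctuations with the data}
Fix a matrix $0\preceq A\preceq\Id$. For $v\in[0,\delta]$, add to the data an independent Gaussian channel with matrix $vA$. Let $F_N^v$ and $\langle\cdot\rangle^v$ be the resulting free energy and conditional expectation. The variable $F_N^v$ has the law of $F_N$ at $r+vA$. The I-MMSE identity, applied with the original posterior as the prior, gives
\[
\frac2\delta\,\E[F_N^\delta-F_N\mid\text{data}]=\frac1\delta\int_0^\delta\E[A\cdot\langle R^x\rangle^v\mid\text{data}]\ud v.
\]
The right side is at least $A\cdot\langle R^x\rangle$, and it exceeds this quantity by at most $\osc(p)$ on average. The left side concentrates by Lemma~\ref{l.conc}. Hence $\E|A\cdot(\langle R^x\rangle-Q)|\le2\osc(p)+o(1)$. The matrix $\langle R^x\rangle$ is symmetric, and finitely many such $A$ span the symmetric matrices. This proves \eqref{e.overlap}.
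\end{proof}

\section{Critical point representation and selection}\label{s.critical}

The goal of this section is the formula for a finite horizon.

\begin{proposition}\label{p.finite}
For the chain started from the uniform law at time $0$,
\[
\lim_{N\to\infty}\frac1NI(X;Y\mid W)=\inf_{q_0,\ldots,q_T\in[0,1]}\ \sum_{t=0}^TL_{\theta_t}(q_{t-1},q_t),\qquad q_{-1}:=0.
\]
\end{proposition}

At $\tau=0$ the sites are independent. Hence $\bF_N(0,\cdot)$ and $S_N(0,\cdot)$ converge locally uniformly to continuous maps $\psi$ and $S$, which are finite averages of one-site quantities. The derivative of $\psi$ is $B(S,\cdot)$, and $S$ is a non-decreasing map of
\[
\cK:=\{0\preceq p\preceq\bar p\},\qquad\bar p:=(\Id,\beta^2\Id),
\]
into itself. The fixed points of $S$ are the critical points of
\[
\Phi(p):=\psi(p)-\tfrac12B(p,p)=\psi(a,r)-\tfrac12a\cdot r.
\]
We first show that every subsequential limit of $\bF_N(1,0)$ is a critical value of $\Phi$, and we prove a lower bound. We then show that the largest critical value is attained at a pair of diagonal matrices.

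\subsection{Interpolation along characteristics}

\begin{lemma}\label{l.critical}
Every subsequential limit of $\bF_N(1,0)$ equals $\Phi(P)$ for some fixed point $P\in\cK$ of $S$. Moreover, for every $0\preceq a\preceq\Id$,
\begin{equation}\label{e.lower}
\liminf_{N\to\infty}\bF_N(1,0)\ge\inf_{r\succeq0}\Phi(a,r).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1/8)$, and put $\tau_0:=1-4\eps$ and $\one:=(\Id,\Id)$. By Proposition~\ref{p.deriv},
\begin{equation}\label{e.start}
|\bF_N(\tau_0,s\one)-\bF_N(1,0)|\le C\eps\qquad\text{for } s\in[\eps,2\eps].
\end{equation}

\step{1: the characteristics}
For $s\in[\eps,2\eps]$ and $\tau\le\tau_0$, let $p(\tau;s)$ solve
\[
p(\tau;s)=s\one+\int_\tau^{\tau_0}S_N(\tau',p(\tau';s))\ud\tau'.
\]
For $N$ large, the bounds on $S_N$ keep this path and its Picard iterates in the interior of the parameter domain, where $S_N$ is smooth in $p$. The same holds for their translates by pairs of operator norm at most $\eps/2$. Since $S_N$ is non-decreasing, the iteration shows that $p(\tau;s')-p(\tau;s)\succeq(s'-s)\one$ for $s\le s'$. Proposition~\ref{p.HJ} thus applies to these paths and to their translates. Writing $P(\tau):=S_N(\tau,p(\tau;s))$, we have
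\begin{equation}\label{e.along}
\frac{\mathrm d}{\mathrm d\tau}\bF_N(\tau,p(\tau;s))=-\tfrac12B(P(\tau),P(\tau))+e_N(\tau,p(\tau;s)).
\end{equation}

\step{2: $P(\tau)$ is nearly constant}
Let $k=\pm\eta k_0$, where $0\preceq k_0\preceq\one$ and $0<\eta\le\eps/2$. Set
\[
\Delta(\tau):=\bF_N(\tau,p(\tau;s)+k)-\bF_N(\tau,p(\tau;s)),\qquad P_k(\tau):=S_N(\tau,p(\tau;s)+k).
\]
The monotonicity of $S_N$ gives $B(P(\tau),k)\le\Delta(\tau)\le B(P_k(\tau),k)$. Up to two terms $e_N$, the derivative of $\Delta$ is
\[
\tfrac12B(P_k,P_k)-B(P_k,P)+\tfrac12B(P,P)=\tfrac12B(P_k-P,P_k-P).
\]
This is non-negative because $P_k-P\succeq0$ or $P_k-P\preceq0$. For all $\tau\le\tau_0$, we therefore have
\[
B(P(\tau),k)\le\Delta(\tau_0)+\mathrm{err}_N(s)\le B(P_k(\tau_0),k)+\mathrm{err}_N(s),
\]
where $\mathrm{err}_N\ge0$ and $\int\mathrm{err}_N(s)\ud s\to0$.

Both $P_k(\tau_0)$ and $P(\tau_0)$ lie between $S_N(\tau_0,(s-\eta)\one)$ and $S_N(\tau_0,(s+\eta)\one)$. The traces of these bounds are monotone and bounded in $s$, so $\int|P_k(\tau_0)-P(\tau_0)|\ud s\le C\eta$. Using both signs of $k$ and a finite spanning family of pairs $k_0$, we obtain
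\[
\limsup_{N\to\infty}\int_\eps^{2\eps}\sup_{\tau\le\tau_0}|P(\tau)-P(\tau_0)|\ud s\le C\eta.
\]
Since $\eta$ is arbitrary, the left side is zero.

\step{3: the critical point}
Choose $s=s_N$ so that $\sup_\tau|P(\tau)-P(\tau_0)|$ and the time integral of $|e_N|$ in \eqref{e.along} both tend to zero. Within the given subsequence, we may assume that $s_N\to s$ and $P(\tau_0)\to P\in\cK$. Then $p(0;s_N)\to s\one+\tau_0P$, so that
\[
P=S(s\one+\tau_0P),\qquad\bF_N(\tau_0,s_N\one)\to\psi(s\one+\tau_0P)-\frac{\tau_0}2B(P,P).
\]
We use \eqref{e.start} and let $\eps\to0$ along a sequence on which $P$ converges. This proves the first claim.

\step{4: the lower bound}
Use instead the path with first component $\eps\,\Id+(\tau_0-\tau)a$, and with second component
\[
r(\tau)=s\,\Id+\int_\tau^{\tau_0}\hQ\ud\tau',
\]
where $\hQ$ is evaluated along the path. As in Step 1, Proposition~\ref{p.HJ} applies. The derivative of $\bF_N$ along this path is $-\frac12a\cdot\hQ+e_N$. For a suitable $s=s_N$, we get
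\[
\bF_N(\tau_0,(\eps\,\Id,s\,\Id))=\psi(\eps\,\Id+\tau_0a,r(0))-\tfrac12a\cdot(r(0)-s\,\Id)+o(1).
\]
The left side is within $C\eps$ of $\bF_N(1,0)$, and the right side is at least $\Phi(a,r(0))-C\eps-o(1)$. This proves \eqref{e.lower}.
\end{proof}

\subsection{Selection of a diagonal critical point}

The next lemma uses only the properties of $\psi$, $S$, $B$ and $\cK$ listed above. We will also apply it with $T=1$ to a different function having the same properties.

\begin{lemma}\label{l.select}
Let $\mathcal D$ be a linear subspace that contains $\bar p$ and satisfies $S(\mathcal D\cap\cK)\subset\mathcal D$. There is a fixed point $A\in\mathcal D\cap\cK$ with the following property. For every fixed point $P\in\cK$, there is a fixed point $P^-\in\cK$ such that
\[
P^-\preceq P,\qquad P^-\preceq A,\qquad\Phi(P)\le\Phi(P^-)\le\Phi(A).
\]
\end{lemma}

\begin{proof}
For an interval $J\subset\R$, let $\cG_J$ be the Green operator of $1-\partial_z^2$ with zero boundary conditions. Its kernel is symmetric, non-negative and increasing in $J$, and $\cG_J1\le1$. The operator $\cG:=\cG_{(0,\infty)}$ satisfies $\cG1=1-e^{-z}$. By translation and monotonicity in $J$, it preserves the class of non-negative non-decreasing functions. Bounded monotone sequences in $\cK$ converge.

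\step{1: construction of $A$}
Iterate the map $v\mapsto\cG S(v)$ from the constant function $\bar p$. The iterates decrease, take values in $\mathcal D\cap\cK$, and are non-decreasing in $z$. Their limit $v^0$ satisfies $v^0=\cG S(v^0)$. Hence $A:=\lim_{z\to\infty}v^0(z)$ is a fixed point in $\mathcal D$.

\step{2: construction of $P^-$}
For a bounded interval $J$, set $w_0:=P$ and $w_{n+1}:=S(\cG_Jw_n)$. This sequence decreases to a limit $w^J$, and we put $v^J:=\cG_Jw^J$. The functions $v^J$ increase with $J$, are covariant under translations, and are bounded by $P$. They also satisfy $v^{(0,\ell)}\preceq v^0\preceq A$. Define
\[
P^-:=\lim_{\rho\to\infty}v^{(-\rho,\rho)}(0).
\]
If $z\in J$ is at distance at least $\rho$ from the boundary, then $v^{(-\rho,\rho)}(0)\preceq v^J(z)\preceq P^-$. It follows that $P^-$ is a fixed point below $P$ and $A$, and that $v^J$ and $w^J$ are uniformly close to $P^-$ far from the boundary.

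Consider the functional
\[
\cE(w):=\int_J\Big(\psi(\cG_Jw)-\tfrac12B(w,\cG_Jw)\Big)\ud z.
\]
The monotonicity of $S$ implies that $\psi(p+k)-\psi(p)\ge B(S(p),k)$ for $k\preceq0$. With $d:=w_{n+1}-w_n\preceq0$, this gives
\[
\cE(w_{n+1})-\cE(w_n)\ge\frac12\int_JB(d,\cG_Jd)\ud z\ge0.
\]
Thus $\cE(w^J)\ge\cE(P)$. Dividing by $|J|$ and letting $|J|\to\infty$ yields $\Phi(P^-)\ge\Phi(P)$.

\step{3: comparison with $A$}
Iterate the map
\[
v\mapsto P^-+\cG(S(v)-P^-)=P^-e^{-z}+\cG S(v)
\]
from the constant function $A$. The iterates decrease, are non-decreasing in $z$, and stay above both $P^-$ and $v^0$. Their limit $v$ therefore satisfies
\[
v''=v-S(v),\qquad v(0)=P^-,\qquad v(\infty)=A,\qquad v'\succeq0.
\]
The quantity $\Phi(v)+\frac12B(v',v')$ has derivative $B(S(v)-v+v'',v')=0$. Since $v$ converges and $v''$ is bounded, $v'$ tends to zero at infinity. Hence
\[
\Phi(A)=\Phi(P^-)+\tfrac12B(v'(0),v'(0))\ge\Phi(P^-).\qedhere
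\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.finite}]
Let $a=\operatorname{diag}(q_0,\ldots,q_{T-1})$. In the one-site model, the spins $X_0,\ldots,X_T$ are independent given $V$ and $Y$. The pair $(V_{t-1},X_t)$ is that of the scalar problem with parameter $q_{t-1}$. Since the spins are centered and uncorrelated, $\psi(a,r)$ is $\frac12\Tr r$ minus the mutual information between the spins and their observations given $V$, averaged over the sites.

For independent inputs, the mutual information through a channel is at most the sum of the informations about each input given all the others. Given the other spins, the Gaussian channel for $X_t$ has signal-to-noise ratio $r_{tt}$. Therefore, with $r_{TT}:=0$,
\begin{equation}\label{e.diag}
-\Phi(a,r)\le\sum_{t=0}^T\Big(j_{\theta_t}(q_{t-1},r_{tt})-\frac{r_{tt}}2(1-q_t)\Big),
\end{equation}
with equality when $r$ is diagonal. Together with \eqref{e.lower}, this gives the upper bound on the mutual information.

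If $a$ and $r$ are both diagonal, then the triples $(V_{t-1},U_{t-1},X_t)$ and their observations are independent for different $t$. The variables $X_t$ and $u_t$ are centered, so $S(a,r)$ is diagonal. By Lemmas~\ref{l.critical} and~\ref{l.select}, we get $\limsup\bF_N(1,0)\le\Phi(A)$ for a diagonal fixed point $A=(a,r)$.

At this point, the derivative of \eqref{e.diag} in each $r_{tt}$ with $t<T$ vanishes. The function $j_\theta(q,\cdot)$ is concave, with derivative at most $1/2$. Taking $q_T:=0$, every term of \eqref{e.diag} therefore equals $L_{\theta_t}(q_{t-1},q_t)$. This gives the matching lower bound.
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

In this section we combine Propositions~\ref{p.compare} and~\ref{p.finite}, and we analyze the resulting variational problems. We begin with some properties of the scalar functions.

The function $\psi_\theta(q,r):=r/2-j_\theta(q,r)$ is the contribution of one time step to $\psi$ at diagonal parameters. By Proposition~\ref{p.deriv} at $\tau=0$, the map
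\[
S_\theta:=(2\partial_r\psi_\theta,\,2\partial_q\psi_\theta)
\]
is continuous and non-decreasing, with values in $[0,1]\times[0,\beta^2]$. In particular, $L_\theta$ is $\beta^2/2$-Lipschitz in $q$. In $q'$ it is convex, non-decreasing and lower semicontinuous, with values in $[0,\log2]$. Hence $L_\theta$ is continuous on $[0,1]^2$. Changing $\theta$ on a set of measure $\delta$ changes $L_\theta$ by at most $\delta\log2$. We also have $L_1(q,q')=\sigma(q)$ and $L_0(q,0)=0$.

Let $\varphi(q):=\E M(\sqrt qZ,1-q)^2$, which is at most $\kappa q$ by (G3). We have $2\partial_rj_0(q,0)=1-\varphi(q)$ and $2\partial_r^2j_0=-\E\Var(x\mid Z,y_r)^2\ge-1$. Therefore
\begin{equation}\label{e.coercive}
L_\theta(q,q')\ge L_0(q,q')\ge\tfrac14\big(q'-\varphi(q)\big)_+^2\ge\tfrac14(q'-\kappa q)_+^2.
\end{equation}

\subsection{Entropy of the steady state}

\begin{proof}[Proof of Theorems~\ref{t.entropy} and~\ref{t.general}]
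By stationarity, we may assume that $\theta_t=0$ outside $\{0,\ldots,T\}$. For $k\ge2$, define
\[
\cI_k^+:=\min_{q_{-k-1}=0}\ \sum_{t=-k}^TL_{\theta_t}(q_{t-1},q_t),\qquad
\cI_k^-:=\min\sum_{t=-k+1}^TL_{\theta_t}(q_{t-1},q_t),
\]
where the starting value $q_{-k}$ is free in the second problem.

\step{1: both quantities converge to $\cI$}
Since $L_0(q,0)=0$, the sequence $\cI_k^+$ decreases to $\cI$. Since $L_\theta\ge0$, we have $\cI_k^-\le\cI$. For a minimizer of the second problem, \eqref{e.coercive} and the Cauchy--Schwarz inequality give
\[
(1-\kappa)\sum_{-k<t<0}q_t\le1+2\sqrt{k\,\cI}.
\]
Thus $q_t\le C/\sqrt k$ for some $-k<t<0$. Replacing all earlier terms by zero shows that $\cI\le\cI_k^-+L_0(0,q_t)$. The last term tends to zero as $k\to\infty$.

\step{2: identification of the limit}
Start $X^\circ$ from the uniform law at time $-k$. By Proposition~\ref{p.finite}, we have $I(X^\circ;Y^\circ\mid W)/N\to\cI_k^+$. Apply the same proposition with $\theta_{-k}$ replaced by $1$, and note that $L_1(0,\cdot)=\log2$. This gives $I(X^\circ;Y^\circ\mid W,X^\circ_{-k})/N\to\cI_k^-$.

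Let $\cE_N$ be as in Proposition~\ref{p.compare}. The entropy of the observations given the chain is the same constant for $X$ and $X^\circ$. By \eqref{e.forward},
\[
\E[I_W(X;Y\mid X_{-k})\mid\cE_N]=N\cI_k^-+o(N).
\]
By the Markov property,
\[
0\le I_W(X;Y)-I_W(X;Y\mid X_{-k})=I_W(X_{-k};Y)\le H_W(X_0)-H_W(X_0\mid X_{-k}).
\]
Let $\mathcal J_k^\pm$ denote the quantities $\cI_k^\pm$ for the scheme in which only $X_0$ is observed. By \eqref{e.forward} and \eqref{e.backward}, the mean of the right side given $\cE_N$ is at most $N(\mathcal J_k^+-\mathcal J_k^-)+o(N)$. Letting $k\to\infty$ and using Step 1, we conclude that $\E[I_W(X;Y)\mid\cE_N]/N\to\cI$.

This holds along any subsequence and for any events $\cE_N$ of probability bounded away from zero. It therefore implies convergence in probability, which proves Theorem~\ref{t.general}. Theorem~\ref{t.entropy} is the case in which $\theta_0=1$ and all other profiles vanish, after a shift of the index $t$.
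\end{proof}

\subsection{Entropy rate and Bayes-optimal error}

\begin{proof}[Proof of Theorem~\ref{t.rate}]
For $q'<1$, let $r(q,q')$ be the smallest maximizer in the definition of $L_\lambda(q,q')$. It is non-increasing in $q$, because $\partial_rj_\lambda$ is, and $\partial_{q'}L_\lambda=r(q,q')/2$. Set
\[
\chi(q):=\frac12\int_0^qr(s,s)\ud s\le L_\lambda(0,1)-L_\lambda(0,0)\le\log2.
\]
We have $r(q,s)\ge r(s,s)$ for $s\ge q$, and the reverse inequality for $s\le q$. Integrating from $q$ to $q'$ gives
\begin{equation}\label{e.calib}
\widetilde L(q,q'):=L_\lambda(q,q')-L^*(\lambda)-\chi(q')+\chi(q)\ge L_\lambda(q,q)-L^*(\lambda)\ge0.
\end{equation}
Consider the scheme in which the spins $i\le\lambda N$ are observed at times $1,\ldots,T$. By \eqref{e.calib}, the corresponding $\cI$ is at least $TL^*(\lambda)-\log2$. A sequence that is constant on $\{0,\ldots,T\}$ shows that it is at most $TL^*(\lambda)+\log2$.

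Let $H_T$ be the entropy of these observations given $W$. By subadditivity, $T\mathfrak r_N(\lambda)\le H_T$. Conditioning each block of length $T$ on the preceding configuration shows that $T\mathfrak r_N(\lambda)\ge H_T-N\log2$. These are the classical bounds of Birch \cite{Birch}. We apply Theorem~\ref{t.general} and let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.bayes}]
Let $\lambda\in(0,1)$. The function $j_\lambda(q,\cdot)$ is strictly concave, with a positive derivative that tends to zero. For $q'<1$, the maximizer $r(q,q')$ is thus unique and continuous. Set $\Phi_\lambda(q,r):=\psi_\lambda(q,r)-qr/2$.

\step{1: minimizers are fixed points}
For $q<1$,
\[
L_\lambda(1,1)-L_\lambda(q,q)\ge\tfrac12(1-q)\big(r(1,q)-\beta^2\big),
\]
and $r(1,q)\to\infty$ as $q\to1$. Hence $1$ is not a minimizer. On $[0,1)$, the derivative of $L_\lambda(q,q)$ is $r/2+\partial_qj_\lambda(q,r)$, evaluated at $r=r(q,q)$. When $r=0$, which is the case at $q=0$, this derivative equals $\lambda\sigma'(q)<0$.

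A minimizer is therefore an interior point with $r>0$, and $(q,r)$ is a fixed point of $S_\lambda$. Conversely, at any fixed point we have $-\Phi_\lambda(q,r)=L_\lambda(q,q)$ by concavity in $r$. The minimizers thus correspond to the fixed points with the largest value of $\Phi_\lambda$.

\step{2: uniqueness}
By submodularity of the entropy and exchangeability of the sites, $\E\mathfrak r_N$ is a concave function of the number of observed spins. Hence $L^*$ is concave, and it is differentiable outside a countable set. Let $\lambda$ be a point of differentiability and $q$ a minimizer. The function $\lambda'\mapsto L_{\lambda'}(q,q)$ touches $L^*$ from above at $\lambda$, so
\[
(L^*)'(\lambda)=\partial_\lambda j_\lambda(q,r)=H(x\mid Z,y_r),\qquad r=r(q,q).
\]
This conditional entropy is strictly decreasing in $q$ and in $r$, since an increase in either parameter adds an observation that changes the posterior mean. Two comparable fixed points that maximize $\Phi_\lambda$ must therefore coincide.

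Apply Lemma~\ref{l.select} to $\psi_\lambda$, with $\mathcal D=\R^2$. If $P$ is a maximizing fixed point, then so are $P^-$ and $A$. It follows that $P=P^-=A$, which proves uniqueness.

\step{3: reduction to Theorem~\ref{t.general}}
Assume from now on that the minimizer $q^*$ is unique. Fix $\vartheta\in(0,1)$, and let $c(m):=\hh(\vartheta m)-\hh(\vartheta)$. If $y_i$ is the product of $X_{0,i}$ with an independent sign of mean $\vartheta$, then $I(X_{0,N};y_N\mid\cF)=\E c(\mm_N)$.

For small $\delta>0$, put $T:=\lceil1/\delta\rceil$ and consider two observation schemes. In the first, we observe the spins $i\le(\lambda-\delta)N$ at times $|t|\le T$, and we perturb the scheme by adding $y_i$ for $(\lambda-\delta)N<i\le\lambda N$. In the second, we observe the spins $i\le\lambda N$ at times $|t|<T$ and all spins at times $\pm T$, and we perturb it by adding $y_i$ for $\lambda N<i\le(\lambda+\delta)N$. Let $d_1$ and $d_2$ be the respective increases of $\cI$ caused by these perturbations.

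Expand the information in the added observations by the chain rule. In the first scheme, each term is conditioned on a randomized function of the data in $\cF$. By exchangeability, it is at least $\E c(\mm_N)$. In the second scheme, the Markov property allows us to add all of $\cF$ to the conditioning, so each term is at most $\E c(\mm_N)$. Theorem~\ref{t.general} yields
\begin{equation}\label{e.sandwich}
\frac{d_2}\delta\le\liminf_{N\to\infty}\E c(\mm_N)\le\limsup_{N\to\infty}\E c(\mm_N)\le\frac{d_1}\delta.
\end{equation}

\step{4: the limit of small $\delta$}
For any of these four schemes, take a sequence that attains $\cI$ up to an error $\delta^2$. Let $(q_t)_{t\in\mathbb Z}$ be a pointwise subsequential limit as $\delta\to0$. Changing finitely many of its terms cannot decrease the action associated with $L_\lambda$. Comparing with the constant $q^*$ gives, for $s+1<t$,
\[
\sum_{s<v\le t}\widetilde L(q_{v-1},q_v)\le\widetilde L(q_s,q^*)+\widetilde L(q^*,q_t).
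\]
The right side is bounded, so \eqref{e.calib} shows that $q_t\to q^*$ as $t\to\pm\infty$. The right side then tends to zero as $s\to-\infty$ and $t\to\infty$. By \eqref{e.calib} again, $q_t=q^*$ for all $t$.

The perturbation affects only the term at time $0$. It adds $\delta\,\E c(\E[x\mid Z,y_r])$ to $j_{\theta_0}(q,r)$. When $(q_{-1},q_0)\to(q^*,q^*)$ and $\delta\to0$, the maximizers in $r$ with and without the perturbation both tend to $r^*$. The perturbation therefore raises $L_{\theta_0}(q_{-1},q_0)$ by $\delta(\E c(\mm^*)+o(1))$.

Up to an error $\delta^2$, each of $d_1$ and $d_2$ lies between the values of this increase at the near-minimizers of the perturbed and unperturbed problems. By \eqref{e.sandwich}, we conclude that $\E\hh(\vartheta\mm_N)\to\E\hh(\vartheta\mm^*)$ for every $\vartheta\in(0,1)$. Since
\[
\hh(m)=\log2-\sum_{k\ge1}\frac{m^{2k}}{2k(2k-1)},
\]
every subsequential limit in law of $\mm_N$ has the same even moments as $\mm^*$. Both laws are symmetric, by invariance under a global spin flip. This proves the convergence in law. The optimal probability of error is $\frac12(1-\E|\mm_N|)$, which gives the last claim.
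\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.jump}]
Borell's inequality \cite{Borell} states that if $F:\R\to[-1,1]$ has Gaussian mean zero, and $Z_1,Z_2$ are standard Gaussian variables with correlation $q\ge0$, then $\E F(Z_1)F(Z_2)\le\frac2\pi\arcsin q$. Thus $\varphi(1/2)\le1/3$, and \eqref{e.coercive} gives $L_\lambda(1/2,1/2)\ge1/144$. On the other hand, $L_\lambda(1,1)=\E\hh(\tanh\beta Z)$. Hence $1/2$ is never a minimizer.

The only minimizer is $0$ at $\lambda=0$, by \eqref{e.coercive}, and it is $1$ at $\lambda=1$, since $\sigma$ is strictly decreasing. The set of $\lambda$ with a minimizer in $[0,1/2]$ and the set of $\lambda$ with a minimizer in $[1/2,1]$ are closed and non-empty, and they cover $[0,1]$. They must therefore intersect, and they can only do so in $(0,1)$.
\end{proof}

\end{document}
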